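\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}
\def\R{{\mathbb R}} \def\Z{{\mathbb Z}} \def\T{{\mathbb T}}
\def\P{{\mathbb P}} \def\E{{\mathbb E}}
\def\LL{{\mathcal L}} \def\PP{{\mathcal P}}
\def\eps{\varepsilon} \def\1{{\bf 1}} \def\wt{\widetilde}
\def\pf{\noindent{\bf Proof.} }
\def\qed{{\hfill $\Box$ \bigskip}}

\begin{document}

\title{\Large\bf Heat kernels of non-symmetric jump processes with measurable coefficients: uniqueness in the plane and its failure in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\alpha\in(0,2)$. Consider a non-local operator on $\R^d$ which at each point agrees with the generator of a symmetric $\alpha$-stable process. The spectral measure may be singular, and its dependence on the point is only assumed to be measurable, bounded and uniformly non-degenerate. For $d=2$ we prove that the martingale problem is well posed, whatever the ellipticity ratio. The solution is a strong Feller process with an analytic semigroup and a square integrable heat kernel. For $d\ge3$ and every non-degenerate symmetric stable process $Z$, we construct a coefficient $\sigma$, whose values are three positive diagonal matrices, such that uniqueness in law for $dX_t=\sigma(X_{t-})\,dZ_t$ fails at every starting point. Thus the theorems of Krylov and Nadirashvili on diffusions with measurable coefficients both hold for jump processes of every order $\alpha$.
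\end{abstract}

\section{Introduction}

Fix $d\ge1$ and $\alpha\in(0,2)$, and write $\delta_f(x;z):=f(x+z)+f(x-z)-2f(x)$. Chen and Zhang \cite{CZ} constructed the heat kernel of the non-symmetric operator
\begin{equation}\label{e:kappa}
f\mapsto \frac12\int_{\R^d}\delta_f(x;z)\frac{\kappa(x,z)}{|z|^{d+\alpha}}\,dz
\end{equation}
when $\kappa$ is even in $z$, lies between two positive constants, and is H\"older continuous in $x$. Kim, Song and Vondra\v{c}ek \cite{KSV} extended the construction to much more general L\'evy densities. Both papers use Levi's method, which needs a modulus of continuity for the coefficient.

These operators are non-local analogues of elliptic operators in non-divergence form. For the latter it is known what happens when all regularity is dropped. Bounded, measurable, uniformly elliptic coefficients determine a unique diffusion in the plane (Krylov \cite{Kr}). In dimension three and higher they need not (Nadirashvili \cite{Na}, see also Safonov \cite{Sa}). We answer the corresponding question for jump processes, whose basic example is the equation
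\begin{equation}\label{e:sde}
dX_t=\sigma(X_{t-})\,dZ_t
\end{equation}
driven by a symmetric $\alpha$-stable process $Z$.

The operators we consider are as follows. For $\theta$ in the unit sphere $S$ of $\R^d$, let
$$
D_\theta f(x):=c_\alpha\int_0^\infty\delta_f(x;r\theta)\,\frac{dr}{r^{1+\alpha}},
$$
where $c_\alpha$ is chosen so that $D_\theta$ has symbol $-|\theta\cdot\xi|^\alpha$. Fix $0<\kappa_0\le\kappa_1$. A Borel kernel $\mu(x,d\theta)$ from $\R^d$ to $S$ is called \emph{admissible} if
\begin{equation}\label{e:adm}
\mu(x,S)\le\kappa_1,\qquad \int_S|\theta\cdot e|^\alpha\,\mu(x,d\theta)\ge\kappa_0\qquad\text{for all }x\in\R^d,\ e\in S.
\end{equation}
We put
\begin{equation}\label{e:L}
\LL^\mu f(x):=\int_S D_\theta f(x)\,\mu(x,d\theta).
\end{equation}
A probability measure on the space of c\`adl\`ag paths in $\R^d$ \emph{solves the martingale problem} for $\LL^\mu$ if $f(X_t)-\int_0^t\LL^\mu f(X_s)\,ds$ is a martingale for every $f\in C_b^2(\R^d)$. Two classes of examples should be kept in mind.

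\begin{description}
\item{(1)} The operators \eqref{e:kappa} with $\kappa$ Borel, bounded between two positive constants, and even and homogeneous of degree zero in $z$.
\item{(2)} The generator of \eqref{e:sde}, where $\sigma$ and $\sigma^{-1}$ are bounded and Borel, and $Z$ is \emph{non-degenerate}. This means that the exponent $\Psi(\xi)=\int_S|\theta\cdot\xi|^\alpha\mu_Z(d\theta)$ of $Z$ is positive for $\xi\ne0$. Here $\mu(x,\cdot)$ is the image of $|\sigma(x)\theta|^\alpha\mu_Z(d\theta)$ under $\theta\mapsto\sigma(x)\theta/|\sigma(x)\theta|$. The process $Z$ may be rotationally invariant, or it may have independent coordinates.
\end{description}

Our first result needs neither continuity nor smallness of oscillation.

\begin{thm}\label{t:main}
Let $d=2$ and let $\mu$ be admissible.

\noindent (i) (Well-posedness) For every initial law, the martingale problem for $\LL^\mu$ has exactly one solution.

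\noindent (ii) (Sobolev estimate) Let $\P_x$ be the solution started at $x$. For $\lambda>0$ and bounded Borel $f\in L^2(\R^2)$, the function $u(x)=\E_x\int_0^\infty e^{-\lambda t}f(X_t)\,dt$ is the unique solution in $H^\alpha(\R^2)$ of $\lambda u-\LL^\mu u=f$, and
$$
\lambda\|u\|_2+\|(-\Delta)^{\alpha/2}u\|_2\le C(\alpha,\kappa_0,\kappa_1)\|f\|_2 .
$$
\end{thm}

The next theorem describes the semigroup $P_t^\mu f(x):=\E_xf(X_t)$.

\begin{thm}\label{t:kernel}
Let $d=2$ and let $\mu$ be admissible. There are $C$ and $\gamma>0$, depending only on $\alpha,\kappa_0,\kappa_1$, such that the following hold.

\noindent (1) (Analyticity) $(P_t^\mu)$ is a Feller semigroup, it is analytic on $C_0(\R^2)$, and $\|\partial_tP^\mu_tf\|_\infty\le Ct^{-1}\|f\|_\infty$.

\noindent (2) (Heat kernel) $P_t^\mu$ has a transition density $p(t,x,y)$. For $t>0$, $x\in\R^2$ and $q\in[1,2]$,
$$
\|p(t,x,\cdot)\|_q\le Ct^{-\frac2\alpha(1-\frac1q)} .
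$$

\noindent (3) (H\"older continuity) For $0<t\le t'$, $x,x'\in\R^2$ and $q\in[1,2]$,
$$
\|p(t,x,\cdot)-p(t',x',\cdot)\|_q\le Ct^{-\frac2\alpha(1-\frac1q)}\Big(\frac{t'-t}{t}+\frac{|x-x'|^\gamma}{t^{\gamma/\alpha}}\Big).
$$
In particular, $(P_t^\mu)$ is strong Feller.

\noindent (4) (Stability) If $\mu_n$ are admissible and $\mu_n(x,\cdot)\to\mu(x,\cdot)$ weakly for almost every $x$, then $\|P_t^{\mu_n}f-P_t^\mu f\|_\infty\to0$ for all $t>0$ and $f\in C_0(\R^2)$.
\end{thm}

The restriction to the plane cannot be removed, for any driving noise.

\begin{thm}\label{t:counter}
Let $d\ge3$ and let $Z$ be a non-degenerate symmetric $\alpha$-stable process in $\R^d$. There is a $\Z^d$-periodic Borel function $\sigma$ with the following properties.

\noindent (1) It takes only three values, each a diagonal matrix with positive entries, and it is locally constant on an open set $O$ of full Lebesgue measure.

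\noindent (2) For every $x\in\R^d$, equation \eqref{e:sde} has two weak solutions started at $x$ with different laws. Both spend zero time outside $O$.
\end{thm}

When $Z$ is rotationally invariant, this gives an operator \eqref{e:kappa} which satisfies all the assumptions of \cite{CZ} except H\"older continuity, and whose martingale problem is ill posed.

\begin{corollary}\label{c:sde}
Let $Z$ be a non-degenerate symmetric $\alpha$-stable process in $\R^d$. Weak existence and uniqueness in law hold for \eqref{e:sde}, for all Borel $\sigma$ with $\sigma$ and $\sigma^{-1}$ bounded, if and only if $d\le2$.
\end{corollary}

We now compare these results with earlier work. For kernels homogeneous in $z$, uniqueness for continuous coefficients goes back to Komatsu \cite{Ko} and to Mikulevi\v{c}ius and Pragarauskas \cite{MP}. Bass and Chen \cite{BC} proved it for \eqref{e:sde} with continuous $\sigma$ and independent coordinates. For inhomogeneous kernels, see \cite{BT} for uniqueness under a Dini-type condition, and \cite{Ry,DJK} for recent Sobolev estimates under Dini and square-Dini conditions. Existence results for discontinuous coefficients are in \cite{Kuhn}. The uniqueness theorems known to us for general measurable coefficients require small oscillation, unless the dependence on $x$ is a scalar factor that a time change removes, as happens when $d=1$ \cite{Za}.

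Homogeneity in $z$ is a real restriction compared with \cite{CZ,KSV}. Without it, integral estimates of the kind used below can fail; see the counterexamples of Jiang and Xu \cite{JX} and of Dong, Jung and Kim \cite{DJK}. We also make no claim about pointwise bounds for $p(t,x,y)$.

The paper is arranged as follows. Section 2 contains the observation behind Theorem \ref{t:main}. All non-constant Fourier coefficients of $|\sin\phi|^\alpha$ have the same sign, which is a case of Schoenberg's theorem on powers of distances \cite{Sch}. Consequently every admissible planar operator is, up to a scalar factor, a strict $L^2$ contraction away from the fractional Laplacian. For $\alpha=2$ the expansion reduces to the classical Beltrami form of a planar elliptic equation, for which see \cite{AIM}.

In Section 3 we study the resolvent. When $\alpha\le1$, functions in $H^\alpha(\R^2)$ need not be bounded, so the $L^2$ theory alone does not reach individual starting points. We obtain boundedness by Stampacchia's truncation method. We then obtain continuity by the Krylov--Safonov covering argument, organized as in \cite{CC,CS}.

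Section 4 prepares the counterexample. Repeated layering on finer and finer scales is the idea of \cite{Na,Sa}. Our splitting scheme is in the spirit of the staircase laminates of \cite{AFS}. It follows the occupation measures of two processes at once, and it rests on two identities between vectors in $\R^3$ that do not involve $\alpha$. Section 5 contains the proofs of the main results.

Throughout, $B_r$ is the open ball of radius $r$ about $0$, and $Q_r$ is the open square of side $r$ about $0$. We write $\|\cdot\|_q$ for the $L^q$ norm, $q'$ for the conjugate exponent, $[\,\cdot\,]_\gamma$ for the global H\"older seminorm, and $\nu(f):=\int f\,d\nu$. The spaces $H^s$ are the $L^2$ Sobolev spaces, $H^\infty:=\bigcap_sH^s$, and $C_0$ consists of the continuous functions vanishing at infinity. We fix $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$. The centered Gaussian density with covariance $\eps^2I$ is denoted by $\eta_\eps$. In the planar arguments, the positive constants $c,C$ depend only on $\alpha,\kappa_0,\kappa_1$ unless a subscript says otherwise.

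\section{Preliminaries}

Clearly $\|\LL^\mu f\|_\infty\le C\|f\|_{C_b^2}$. The admissible kernels form a convex set. This set is invariant under scaling: if $\mu'(x,\cdot)=\mu(x_0+rx,\cdot)$, then
\begin{equation}\label{e:scale}
\LL^{\mu'}[f(x_0+r\,\cdot)](x)=r^\alpha(\LL^\mu f)(x_0+rx).
\end{equation}
In particular $\|\LL^\mu\zeta(\cdot/n)\|_\infty\to0$ as $n\to\infty$. By cutting off, it suffices to check the martingale property for $f\in C_c^2$. If $\pi_t$ is the law of $X_t$ under a solution, then
\begin{equation}\label{e:dynkin}
\int_0^\infty e^{-\lambda t}\pi_{s+t}(\lambda f-\LL^\mu f)\,dt=\pi_s(f),\qquad f\in C_b^2,\ \lambda>0,\ s\ge0 .
\end{equation}

We use four standard facts.

\begin{description}
\item{(M1)} If, for every initial law, any two solutions have the same one-dimensional distributions, then solutions are unique \cite[Theorem 4.4.2]{EK}.
\item{(M2)} If $x\mapsto\mu(x,\cdot)$ is weakly continuous, then there is a solution from every starting point \cite[Theorem 4.5.4]{EK}.
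\item{(M3)} The set of all solutions with a given starting point, for all admissible kernels, is tight \cite[Theorems 3.9.1 and 3.9.4]{EK}.
\item{(M4)} The laws of the weak solutions of \eqref{e:sde} are exactly the solutions of the corresponding martingale problem \cite{Ku}.
\end{description}
Non-explosion in (M2) and compact containment in (M3) follow by using the test functions $\zeta(\cdot/n)$.

\subsection{A representation of planar operators}

In this subsection and in Section 3, $d=2$ and $\Lambda:=(-\Delta)^{\alpha/2}$.

\begin{lemma}\label{l:sign}
There are $m>0$ and $b_n=b_{-n}\ge0$, $n\in\Z\setminus\{0\}$, with $b_1>0$, such that
$$
|\sin\phi|^\alpha=m\Big(1-\sum_{n\ne0}b_ne^{2in\phi}\Big),\qquad \sum_{n\ne0}b_n=1 .
$$
\end{lemma}
\pf Since $0<\alpha/2<1$, we have $(1-t)^{\alpha/2}=1-\sum_{k\ge1}a_kt^k$ on $[-1,1]$, where $a_k>0$ and $\sum a_k=1$. Hence
$$
|\sin\phi|^\alpha=2^{-\alpha/2}\Big(1-\sum_{k\ge1}a_k\cos^k2\phi\Big).
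$$
Each $\cos^k2\phi$ is a convex combination of the functions $e^{2in\phi}$. This gives the expansion, its absolute convergence and the signs, with $m$ equal to the mean of $|\sin\phi|^\alpha$. Taking $\phi=0$ gives $\sum b_n=1$. \qed

Write $\theta=(\cos\vartheta,\sin\vartheta)$ and $\xi=|\xi|(\cos\varphi,\sin\varphi)$. Let $M_n$ be the Fourier multiplier with symbol $e^{2in\varphi}$; it is unitary on $L^2$. For admissible $\mu$ define
$$
a(x):=m\,\mu(x,S),\qquad v_n(x):=\frac{(-1)^n}{\mu(x,S)}\int_Se^{-2in\vartheta}\mu(x,d\theta),\qquad Tg:=\sum_{n\ne0}b_n\,v_n\,M_ng .
$$
By \eqref{e:adm}, $m\kappa_0\le a\le m\kappa_1$.

\begin{prop}\label{p:rep}
For $f\in H^\infty$,
\begin{equation}\label{e:rep}
\LL^\mu f=-a\,(I-T)\Lambda f,\qquad\text{and}\qquad \|T\|_{L^2\to L^2}\le1-4b_1(\kappa_0/\kappa_1)^{2/\alpha}<1 .
\end{equation}
\end{prop}
\pf Since $|\theta\cdot\xi|=|\xi|\,|\sin(\varphi-\vartheta+\pi/2)|$, Lemma \ref{l:sign} gives
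$$
|\theta\cdot\xi|^\alpha=m|\xi|^\alpha\Big(1-\sum_{n\ne0}(-1)^nb_ne^{-2in\vartheta}e^{2in\varphi}\Big).
$$
Fourier inversion and integration against $\mu(x,d\theta)$ give the identity at every $x$.

Fix $x$ and put $\bar\mu:=\mu(x,\cdot)/\mu(x,S)$. Choose $e=(\cos\varphi,\sin\varphi)$ so that $\int e^{2i(\vartheta-\varphi)}d\bar\mu=-|v_1(x)|$. By Jensen's inequality and \eqref{e:adm},
$$
1-|v_{\pm1}(x)|=2\int|\theta\cdot e|^2d\bar\mu\ge2\Big(\int|\theta\cdot e|^\alpha d\bar\mu\Big)^{2/\alpha}\ge2(\kappa_0/\kappa_1)^{2/\alpha}.
$$
Also $|v_n|\le1$ for every $n$. The bound follows from $\|T\|\le\sum b_n\|v_n\|_\infty$ and $\sum b_n=1$. \qed

Thus $\LL^\mu$ extends to a bounded operator from $H^\alpha$ to $L^2$. Mollification shows that on $C_c^2$ this extension agrees almost everywhere with \eqref{e:L}.

\section{Analysis of the resolvent of $\LL^\mu$ in the plane}

\subsection{Solvability in $L^2$}

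For admissible $\mu$, the kernel $\mu_\eps(x,\cdot):=\int\eta_\eps(x-y)\mu(y,\cdot)\,dy$ is admissible, and $\mu_\eps(x,\cdot)\to\mu(x,\cdot)$ weakly for almost every $x$. We call kernels of the form $\mu_\eps$ \emph{smooth}. For a smooth kernel, every derivative of $a$ and of $av_n$ is bounded, uniformly in $n$.

\begin{prop}\label{p:L2}
Let $\mu$ be admissible and $\lambda>0$.

\noindent (a) The map $\lambda-\LL^\mu:H^\alpha\to L^2$ is bijective. Its inverse $R_\lambda=R_\lambda^\mu$ satisfies $\lambda\|R_\lambda f\|_2+\|\Lambda R_\lambda f\|_2\le C\|f\|_2$.

\noindent (b) If $\mu_n$ are admissible and $\mu_n(x,\cdot)\to\mu(x,\cdot)$ weakly for almost every $x$, then $R_\lambda^{\mu_n}f\to R_\lambda^\mu f$ in $H^\alpha$ for every $f\in L^2$.

\noindent (c) If $\mu$ is smooth, then $R_\lambda H^\infty\subset H^\infty$.

\noindent (d) $R_\lambda$ preserves positivity, and $\lambda\|R_\lambda f\|_\infty\le\|f\|_\infty$ for $f\in L^2\cap L^\infty$.
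\end{prop}
\pf {\it Step 1: (a) holds when $a\equiv1$.} In this case
$$
\lambda-\LL^\mu=\big(I-T\Lambda(\lambda+\Lambda)^{-1}\big)(\lambda+\Lambda).
$$
Since $\|\Lambda(\lambda+\Lambda)^{-1}\|\le1$, Proposition \ref{p:rep} shows that the first factor is invertible on $L^2$, with a bound independent of $\lambda$.

\noindent{\it Step 2: (a) implies (b), (c) and (d).} This step applies both to the class of kernels with $a\equiv1$ and to the class of all admissible kernels. Each class is closed under mollification.

Under the assumption of (b), the functions $a$ and $av_j$ associated with $\mu_n$ converge boundedly almost everywhere. So $\LL^{\mu_n}u\to\LL^\mu u$ in $L^2$ for every $u\in H^\alpha$. Now (b) follows from
$$
R_\lambda^{\mu_n}f-R_\lambda^\mu f=R_\lambda^{\mu_n}(\LL^{\mu_n}-\LL^\mu)R^\mu_\lambda f .
$$

For (c), let $u=R_\lambda f$ and let $\tau_h$ denote translation by $h$. Then
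$$
(\lambda-\LL^\mu)(\tau_hu-u)=\tau_hf-f+(\LL^{\tau_h\mu}-\LL^\mu)\tau_hu .
$$
If $f\in H^1$, the right side is $O(|h|)$ in $L^2$, so $u\in H^{\alpha+1}$. Moreover $(\lambda-\LL^\mu)\partial_ju=\partial_jf+\LL'u$, where $\LL'$ is obtained by differentiating the coefficients in \eqref{e:rep}. It maps $H^{\alpha+k}$ into $H^k$ for every $k$. Induction gives $R_\lambda H^k\subset H^{\alpha+k}$.

For (d), first let $\mu$ be smooth and $f\in H^\infty$. Then $u=R_\lambda f$ belongs to $C_b^2\cap C_0$, and the equation holds at every point. We have $\LL^\mu u\le0$ at a maximum of $u$ and $\LL^\mu u\ge0$ at a minimum. Hence $\min(\inf f,0)\le\lambda u\le\max(\sup f,0)$. The general case follows by mollifying $f$ and $\mu$ and using (b).

\noindent{\it Step 3: (a) holds in general.} The kernel $\wt\mu:=\mu/a$ is admissible with constants $\kappa_0/(m\kappa_1)$ and $1/m$, and Steps 1 and 2 apply to it. Let $\wt R_\beta$ be its resolvent. Put
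$$
\beta_0:=\frac{\lambda}{m\kappa_1},\qquad\beta_1:=\frac{2\lambda}{m\kappa_0},\qquad V:=\beta_1-\frac\lambda a,\qquad K:=(\beta_1-\beta_0)\wt R_{\beta_1}.
$$
Then $0\le V\le\beta_1-\beta_0$, and $\lambda u-\LL^\mu u=f$ is equivalent to
\begin{equation}\label{e:fix}
u=\wt R_{\beta_1}(f/a+Vu).
\end{equation}
Iterating the identity $\wt R_{\beta_0}=\wt R_{\beta_1}+K\wt R_{\beta_0}$ and using positivity, we get
\begin{equation}\label{e:series}
\sum_{j\ge0}K^j\wt R_{\beta_1}g\le\wt R_{\beta_0}g,\qquad 0\le g\in L^2 .
\end{equation}
Therefore $u:=\sum_{j\ge0}(\wt R_{\beta_1}V)^j\wt R_{\beta_1}(f/a)$ converges in $L^2$, solves \eqref{e:fix}, and satisfies $|u|\le\wt R_{\beta_0}|f/a|$. So $\lambda\|u\|_2\le C\|f\|_2$. By \eqref{e:fix} and Step 1, also $\|\Lambda u\|_2\le C\|f\|_2$.

If $u$ solves \eqref{e:fix} with $f=0$, then $|u|\le K^j|u|$ for all $j$. By \eqref{e:series}, $K^j|u|\to0$ almost everywhere. Hence $u=0$. \qed

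\subsection{A maximum principle}

\begin{lemma}\label{l:kato}
If $w\in C_b^2$ and $\{w>0\}$ is bounded, then $w^+\le R_1\big((w-\LL^\mu w)^+\1_{\{w>0\}}\big)$ almost everywhere.
\end{lemma}
\pf Let $\Phi$ be smooth and convex, with $\Phi=0$ on $(-\infty,0]$ and $0\le\Phi'\le1$. Then $\Phi(w)\in C_c^2$. Convexity gives $\LL^\mu\Phi(w)\ge\Phi'(w)\LL^\mu w$ and $\Phi(w)\le w\Phi'(w)$. Thus
$$
\Phi(w)-\LL^\mu\Phi(w)\le(w-\LL^\mu w)^+\1_{\{w>0\}}.
$$
Apply $R_1$, and let $\Phi(t)$ tend to $t^+$. \qed

Put $q_0:=2+\alpha$, so that $H^\alpha\subset L^{q_0}$. Fix an integer $k_0=k_0(\alpha)$ such that $p_0:=2k_0$ satisfies $1/p_0<1/2-1/q_0$.

\begin{prop}\label{p:Lp}
Suppose that $2\le r\le s\le\infty$ and $1/r-1/s\le1/p_0$. Then $\|R_\lambda f\|_s\le C_\lambda\|f\|_r$ for all $f\in L^2\cap L^r$.
\end{prop}
\pf By \eqref{e:scale} we may take $\lambda=1$. By Proposition \ref{p:L2}, the bound holds when $(r,s)$ is $(2,2)$, $(2,q_0)$ or $(\infty,\infty)$. By interpolation it holds for $(p_0,p_0)$, and it remains only to treat $(p_0,\infty)$.

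By approximation, we may assume that $\mu$ is smooth and that $f\in C_c^\infty$ with $\|f\|_{p_0}=1$. Let $u=R_1f\in H^\infty$ and $\psi(h):=|\{u>h\}|$. For $h>0$, Lemma \ref{l:kato} with $w=u-h$ gives
$$
\|(u-h)^+\|_{q_0}\le C\|f\1_{\{u>h\}}\|_2\le C\psi(h)^{1/2-1/p_0}.
$$
Consequently
$$
\psi(h')\le C(h'-h)^{-q_0}\psi(h)^{\beta},\qquad h'>h>0,\qquad \beta:=q_0(1/2-1/p_0)>1 .
$$
Also $\psi(1)\le\|u\|_{p_0}^{p_0}\le C$. Take $h_j=1+H(1-2^{-j})$. If $H$ is a large enough constant, induction gives $\psi(h_j)\le\psi(1)2^{-jq_0/(\beta-1)}$. Hence $u\le1+H$. The same argument applies to $-u$. \qed

Together with Lemma \ref{l:kato}, this yields
\begin{equation}\label{e:abp}
\sup w\le C\big\|(w-\LL^\mu w)^+\1_{\{w>0\}}\big\|_{p_0}
\end{equation}
for all $w\in C_b^2$ such that $\{w>0\}$ is bounded.

\subsection{H\"older estimates}

\begin{lemma}\label{l:barrier}
There is a non-negative $\phi\in C_c^2$, vanishing outside $B_3$ and with $\phi\ge2$ on $Q_3$, such that for every admissible $\mu$,
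$$
\LL^\mu\phi\ge\phi\quad\text{outside }B_{1/2},\qquad \LL^\mu\phi\ge-C\phi\quad\text{on }\R^2 .
$$
\end{lemma}
\pf Let $h(x):=9-|x|^2$ and $\phi_0:=(h^+)^N$, with $N\ge3$ to be chosen. If $|x|\ge3$, then $\LL^\mu\phi_0(x)\ge0=\phi_0(x)$. So let $1/2\le|x|<3$, and write $h=h(x)$. We have $h(x\pm r\theta)=h-r^2\mp2r\,x\cdot\theta$. By convexity,
$$
\delta_{\phi_0}(x;r\theta)\ge2\big((h-r^2)^+\big)^N-2h^N\ge-2h^N\min(1,Nr^2/h).
$$

Define $c_1$ by $(2c_1)^\alpha\kappa_1=\kappa_0/2$. By \eqref{e:adm}, the set $\Gamma:=\{\theta:|\theta\cdot x|\ge c_1\}$ satisfies $\mu(x,\Gamma)\ge\kappa_0/2$. Let $\theta\in\Gamma$ and $c_1h/18\le r\le c_1h/9$. Then $r\le c_1$, so one of the numbers $h(x\pm r\theta)$ is at least $h+c_1r\ge(1+c_1^2/18)h$. For such $\theta$ and $r$,
$$
\delta_{\phi_0}(x;r\theta)\ge h^N\big((1+c_1^2/18)^N-2\big).
$$
We integrate these two bounds and use $h^{-\alpha}\ge ch^{-\alpha/2}$. For large $N$ this gives
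$$
\LL^\mu\phi_0(x)\ge h^{N-\alpha/2}\Big(c\big((1+c_1^2/18)^N-2\big)-CN^{\alpha/2}\Big)\ge h^N .
$$
Let $\phi$ be a large multiple of $\phi_0$. The second inequality holds on $B_{1/2}$ because there $\LL^\mu\phi$ is bounded and $\phi\ge2$. \qed

\begin{lemma}\label{l:growth}
There are $\tau,\eps_1\in(0,1)$ with the following property. Suppose that $u\in C_b^2$, that $u\ge0$ on $\R^2$, that $\LL^\mu u\le\eps_1$ in $B_3$, and that $|\{u\ge1/2\}\cap Q_1|\ge1/2$. Then $u\ge\tau$ on $Q_3$.
\end{lemma}
\pf Let $M:=\sup\phi$. Suppose that $v\in C_b^2$ satisfies
\begin{equation}\label{e:hyp}
v\ge0\ \text{ on }\R^2,\qquad\LL^\mu v\le\eps_0\ \text{ in }B_3,\qquad\inf_{Q_3}v\le1 .
\end{equation}
Then $w:=\phi-v$ has $\sup w\ge1$ and $\{w>0\}\subset B_3\cap\{v\le M\}$. On $\{w>0\}$ we have $w-\LL^\mu w\le C\1_{Q_1}+\eps_0$. By \eqref{e:abp},
$$
1\le C\,|\{v\le M\}\cap Q_1|^{1/p_0}+C\eps_0 .
$$
So we can fix $\eps_0,b\in(0,1)$ such that \eqref{e:hyp} implies $|\{v>M\}\cap Q_1|\le b$.

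We claim that $A_j:=\{v>M^j\}\cap Q_1$ satisfies $|A_j|\le b^j$ for all $j\ge1$. Let $j\ge2$, and let $Q$ be a proper dyadic subsquare of $Q_1$, with center $x_0$ and side $r$. Suppose that the dyadic parent of $Q$ is not contained in $A_{j-1}$. By \eqref{e:scale}, the function $M^{1-j}v(x_0+r\,\cdot)$ satisfies \eqref{e:hyp} for a rescaled kernel. Hence $|A_j\cap Q|\le b|Q|$.

It follows that every maximal dyadic square $Q$ with $|A_j\cap Q|>b|Q|$ has its parent inside $A_{j-1}$. These squares are proper, since $|A_j|\le b$. Their parents cover $A_j$ up to a null set, and $A_j$ has density at most $b$ in each parent. Summing over the maximal parents gives $|A_j|\le b|A_{j-1}|$, and the claim follows.

Choose $j$ with $b^j<1/2$, and put $\tau:=1/(4M^j)$ and $\eps_1:=\tau\eps_0$. If $\inf_{Q_3}u\le\tau$, then $v=u/\tau$ satisfies \eqref{e:hyp}. So $|\{u>1/4\}\cap Q_1|<1/2$, contrary to the assumption. \qed

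\begin{prop}\label{p:holder}
There is $\gamma=\gamma(\alpha,\kappa_0,\kappa_1)>0$ such that, for every $f\in L^2\cap L^\infty$, the function $R_1f$ has a version in $C_0$ with $[R_1f]_\gamma\le C\|f\|_\infty$.
\end{prop}
\pf We first show that
\begin{equation}\label{e:apriori}
[u]_\gamma\le C(\|u\|_\infty+\|\LL^\mu u\|_\infty),\qquad u\in C_b^2 .
\end{equation}
The numbers $K\ge6$ and $\gamma\le\alpha/2$ will be chosen below, in this order. Let $H:=[u]_\gamma$. It is finite, and we may assume that $H>0$. Pick $x\ne y$ such that $|u(x)-u(y)|\ge(1-\tau/2)Hr^\gamma$, where $r:=|x-y|$. If $r\ge1$, then $H\le4\|u\|_\infty$. So suppose that $r<1$, and put $v:=u(x+r\,\cdot)/(Hr^\gamma)$. For the rescaled kernel $\mu'$ we have
$$
[v]_\gamma=1,\qquad \mathop{\rm osc}_{Q_3}v\ge1-\tau/2,\qquad\|\LL^{\mu'}v\|_\infty\le\|\LL^\mu u\|_\infty/H .
$$

Let $\omega:=(4K)^\gamma$. The set $v(B_{2K})$ lies in an interval $[l,l+\omega]$. Replacing $v$ by $-v$ if necessary, we may assume that $v\ge l+\omega/2$ on at least half of $Q_1$. The function $w:=\zeta(\cdot/K)(v-l)/\omega$ is non-negative. It equals $(v-l)/\omega$ on $B_K$, and it differs from $(v-l)/\omega$ by at most $1+|z|^\gamma$ at any point $z$. Therefore, in $B_3$,
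$$
\LL^{\mu'}w\le\|\LL^\mu u\|_\infty/H+C\int_{K-3}^\infty t^{\alpha/2}\,\frac{dt}{t^{1+\alpha}} .
$$
Choose $K$ so that the last term is at most $\eps_1/2$. Then choose $\gamma$ so that $(1-\tau)(4K)^\gamma<1-\tau/2$. If $H\ge2\|\LL^\mu u\|_\infty/\eps_1$, Lemma \ref{l:growth} gives $w\ge\tau$ on $Q_3$. Then $\mathop{\rm osc}_{Q_3}v\le(1-\tau)\omega<1-\tau/2$, a contradiction. This proves \eqref{e:apriori}.

Now apply \eqref{e:apriori} to $u_\eps:=R_1^{\mu_\eps}(f*\eta_\eps)\in H^\infty$. By Proposition \ref{p:L2}, $[u_\eps]_\gamma\le C\|f\|_\infty$ and $u_\eps\to R_1f$ in $L^2$. So $R_1f$ has a version with the same H\"older bound. A uniformly continuous function in $L^2$ vanishes at infinity. \qed

From now on $R_\lambda f$ denotes the continuous version. By scaling, it exists for every $\lambda>0$.

\section{Construction of layered coefficients in dimension $d\ge3$}

In this section $d\ge3$, and $Z$ is as in Theorem \ref{t:counter}, with exponent $\Psi$. For $r=1,2,3$, let $\sigma^{(r)}$ be the positive diagonal matrix determined by
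$$
\Psi(\sigma^{(r)}e_r)=22,\qquad\Psi(\sigma^{(r)}e_j)=1\quad\text{for }j\ne r .
$$
Let $\LL_r$ be the generator of $\sigma^{(r)}Z$. Define
$$
\Sigma:=\{s\in[1,22]^3:s_1+s_2+s_3=24\},\qquad\LL^s:=\sum_{r=1}^3\frac{s_r-1}{21}\,\LL_r,\quad s\in\Sigma .
$$
The map $s\mapsto\LL^s$ is affine, and it sends the three vertices of the triangle $\Sigma$ to $\LL_1,\LL_2,\LL_3$. Let $\Lambda_1$ be the one-dimensional operator with symbol $|\xi|^\alpha$. On functions of a single coordinate,
\begin{equation}\label{e:axis}
\LL^s[g(y_j)]=-s_j(\Lambda_1g)(y_j),\qquad j=1,2,3 .
\end{equation}

A \emph{field} is a Borel map $s$ from $\T^d=\R^d/\Z^d$ to $\Sigma$. It defines the periodic operator $f\mapsto\LL^{s(y)}f(y)$, which has the form \eqref{e:L} with constants $\kappa_0,\kappa_1$ depending only on $Z$. Let $x\in\T^d$, and let $G$ be a probability measure on $\T^d$. We call $(x,G)$ a \emph{resolvent pair} for $s$ if
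\begin{equation}\label{e:pair}
\int\big(f(y)-\LL^{s(y)}f(y)\big)\,G(dy)=f(x)\qquad\text{for all }f\in C^\infty(\T^d).
\end{equation}
Suppose that $\P$ solves the martingale problem for $s$ from $x$. Let $G_\P$ be the projection to $\T^d$ of the measure $\int_0^\infty e^{-t}\P(X_t\in\cdot)\,dt$. By \eqref{e:dynkin}, $(x,G_\P)$ is a resolvent pair for $s$.

A \emph{wall} is a set $\{y\in\T^d:y_j=c\}$ with $j\le3$.

\begin{lemma}\label{l:wall}
There is a function $\varpi$ with $\varpi(0+)=0$ and the following property. For every field and every resolvent pair $(x,G)$, the open $\eps$-neighborhood of any wall has $G$-measure at most $\varpi(\eps)$. The same bound holds for weak limits of such measures. In particular, none of these measures charges a wall.
\end{lemma}
\pf Let $g\in C^\infty(\T)$ satisfy $\1_{(c-\eps,c+\eps)}\le g\le\1_{(c-2\eps,c+2\eps)}$, and let $u:=(1+\Lambda_1)^{-1}g$. Then $u$ is the convolution of $g$ with a fixed probability density on $\T$, the periodized resolvent density of the one-dimensional stable process. Hence $\|u\|_\infty\to0$ as $\eps\to0$, uniformly in $c$. By \eqref{e:axis} and \eqref{e:pair} with $f(y)=u(y_j)$,
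$$
\int g(y_j)\,G(dy)\le\int s_j(y)g(y_j)\,G(dy)=u(x_j)+\int(s_j(y)-1)u(y_j)\,G(dy)\le22\|u\|_\infty .
$$
Upper bounds on open sets pass to weak limits. \qed

\subsection{Two splitting identities}

A \emph{state} is a pair $\omega=(\omega^1,\omega^2)$ of vectors in $(0,\infty)^3$. States are added componentwise. For $w,\rho\in(0,\infty)^3$ we write
$$
[w;\rho]:=\big(w,\ (w_1\rho_1,w_2\rho_2,w_3\rho_3)\big),\qquad |w|:=w_1+w_2+w_3,\qquad\overline w:=24w/|w| .
$$
The vectors $\overline{\omega^1}$ and $\overline{\omega^2}$ will be the values of two fields on a box. They are equal exactly when the three ratios $\rho_j$ are equal.

A \emph{splitting of $\omega$ in direction $j$} is an identity $K\omega=\sum_\ell\omega_\ell$, with $K>0$, in which all the states have the same ratio $\rho_j$. For such a splitting, the numbers
$$
t_\ell:=\frac{(\omega^i_\ell)_j}{K(\omega^i)_j}
$$
do not depend on $i\in\{1,2\}$, and they sum to one. The numbers $p^i_\ell:=|\omega^i_\ell|/(K|\omega^i|)$ also sum to one, and
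\begin{equation}\label{e:weights}
\sum_\ell p^i_\ell\,\overline{\omega^i_\ell}=\overline{\omega^i},\qquad p^i_\ell\,\big(\overline{\omega^i_\ell}\big)_j=t_\ell\,\big(\overline{\omega^i}\big)_j .
\end{equation}

For $c,g\in\R$ with $|c-1|+3|g|\le1/2$, define
\begin{align*}
{\sf T}(c,g)&:=[(1,1,4);(c,\ c,\ c+g)],\\
{\sf U}(c,g)&:=[(5,2,5);(c-g/3,\ c+g/3,\ c+g)],\\
{\sf V}(c,g)&:=[(1,1,22);(c+g,\ c+g,\ c+g)].
\end{align*}
A state has \emph{type} ${\sf T}$, ${\sf U}$ or ${\sf V}$ if it is obtained from one of these by permuting the three coordinates. A superscript $(jk)$ denotes the exchange of coordinates $j$ and $k$.

\begin{lemma}\label{l:split}
(a) Put $c':=c+g/3$ and $g':=5g/6$. Then $|c'-1|+3|g'|\le1/2$, and
\begin{align}
8\,{\sf T}(c,g)&={\sf U}(c,g)+{\sf U}(c,g)^{(12)}+{\sf V}(c,g),\label{e:s1}\\
{\sf U}(c,g)&={\sf T}(c',-g')^{(13)}+{\sf T}(c',g').\label{e:s2}
\end{align}
These are splittings in directions $3$ and $2$, respectively.

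\noindent (b) For a state of any of the three types, $\overline{\omega^1},\overline{\omega^2}\in\Sigma$. For type ${\sf V}$ they are the same vertex of $\Sigma$.

\noindent (c) In \eqref{e:s1}, the state of type ${\sf V}$ has $t_\ell$, $p^1_\ell$ and $p^2_\ell$ all at least $1/6$.
\end{lemma}
\pf (a) We have $|c'-1|+3|g'|\le|c-1|+17|g|/6$. For \eqref{e:s1}, note that $(5,2,5)+(2,5,5)+(1,1,22)=(8,8,32)$, that all third ratios equal $c+g$, and that
$$
5(c-g/3)+2(c+g/3)+(c+g)=8c .
$$
For \eqref{e:s2}, note that $(4,1,1)+(1,1,4)=(5,2,5)$, that all second ratios equal $c'$, and that
$$
4(c'-g')+c'=5(c-g/3),\qquad c'+4(c'+g')=5(c+g).
$$

(b) All ratios lie in $[1/2,3/2]$. For types ${\sf T}$ and ${\sf U}$, each coordinate of $\omega^1$ is at least $|\omega^1|/6$. So each coordinate of $\omega^2$ is at least $|\omega^2|/18$. The claim for type ${\sf V}$ is immediate.

(c) Here $t_\ell=22/32$, $p^1_\ell=1/2$ and $p^2_\ell\ge p^1_\ell/3$. \qed

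Identity \eqref{e:s2} is the step that needs three dimensions. It separates a low ratio in one coordinate from a high ratio in another, while the ratio in a third coordinate stays fixed.

\subsection{Homogenization of layers}

A \emph{box} is a set $B\times\T^{d-3}$, where $B\subset(0,1)^3$ is a product of open intervals. A \emph{pattern} $\PP$ is a finite family of disjoint boxes that covers $\T^d$ except for a subset of finitely many walls. Each box is labelled by a state of one of the three types. Boxes of type ${\sf V}$ are called \emph{terminal}. A pattern defines two fields $s^1$ and $s^2$. On a box labelled $\omega$ we put $s^i=\overline{\omega^i}$, and off the boxes we put $s^i=(22,1,1)$.

For an integer $N\ge1$, the \emph{refinement} $\PP^N$ is defined as follows. Terminal boxes are kept. Let $Q$ be any other box. Its label has a splitting in some direction $j$, given by \eqref{e:s1} or \eqref{e:s2} after a permutation. Divide $\T$ into consecutive open arcs $I_\ell$ of lengths $t_\ell$, and put
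$$
Q^N_\ell:=\{y\in Q:Ny_j\in I_\ell\}.
$$
We replace $Q$ by the boxes that make up the sets $Q_\ell^N$, and give those in $Q^N_\ell$ the label $\omega_\ell$. The fields of $\PP^N$ are denoted by $s^{1,N}$ and $s^{2,N}$.

\begin{lemma}\label{l:hom}
Fix $i\in\{1,2\}$. Let $(x_N,G_N)$ be resolvent pairs for $s^{i,N}$, and suppose that $x_N\to x$ and $G_N\to G$ weakly along a sequence $N\to\infty$. Then, for every non-terminal box $Q$ of $\PP$ and every $\ell$,
\begin{equation}\label{e:hom}
\1_{Q^N_\ell}G_N\to p^i_\ell\,\1_QG\quad\text{weakly}.
\end{equation}
Moreover, $(x,G)$ is a resolvent pair for $s^i$.
\end{lemma}
\pf By Lemma \ref{l:wall}, neither $G_N$ nor $G$ charges a wall. Hence $\1_QG_N\to\1_QG$ for every box $Q$ of $\PP$. Fix a non-terminal $Q$, with label $\omega$ and direction $j$. Along a subsequence, $\1_{Q^N_\ell}G_N\to G_\ell$ for each $\ell$, and $\sum_\ell G_\ell=\1_QG$. It suffices to identify $G_\ell$.

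Let $0\le\chi\in C_c^\infty(Q)$ and $n\in\Z\setminus\{0\}$, and put $f_N(y):=N^{-\alpha}\chi(y)e^{2\pi\sqrt{-1}\,nNy_j}$. We use the product rule
$$
\delta_{uv}(y;z)=u(y)\delta_v(y;z)+v(y)\delta_u(y;z)+\sum_\pm\big(u(y\pm z)-u(y)\big)\big(v(y\pm z)-v(y)\big).
$$
The contribution of the last sum to $\LL^sf_N$ is at most a constant times
$$
N^{-\alpha}\int_0^\infty\min(1,r)\min(1,Nr)\frac{dr}{r^{1+\alpha}}=\int_0^\infty\min(1,r/N)\min(1,r)\frac{dr}{r^{1+\alpha}},
$$
which tends to $0$ by dominated convergence. So \eqref{e:axis} gives
$$
\LL^sf_N(y)=-|2\pi n|^\alpha s_j\,\chi(y)e^{2\pi\sqrt{-1}\,nNy_j}+o(1),
$$
uniformly in $y\in\T^d$ and $s\in\Sigma$.

Let $\nu_N$ be the image of the measure $\chi\,s^{i,N}_jG_N$ under the map $y\mapsto Ny_j\in\T$. Since $f_N\to0$ uniformly, \eqref{e:pair} shows that every non-zero Fourier coefficient of $\nu_N$ tends to $0$. The total mass of $\nu_N$ tends to $W:=\sum_\ell(\overline{\omega^i_\ell})_jG_\ell(\chi)$. Hence $\nu_N$ converges to $W$ times Lebesgue measure. Evaluating on $I_\ell$, we find that
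$$
\big(\overline{\omega^i_\ell}\big)_j\,G_\ell(\chi)=t_\ell W .
$$
By the second relation in \eqref{e:weights}, $G_\ell(\chi)=p^i_\ell W/(\overline{\omega^i})_j$. Summing over $\ell$ gives $G(\chi)=W/(\overline{\omega^i})_j$, so $G_\ell(\chi)=p^i_\ell G(\chi)$. Since $G_\ell\le\1_QG$, this proves \eqref{e:hom}.

Let $f\in C^\infty(\T^d)$. By \eqref{e:hom}, the first relation in \eqref{e:weights}, and the affinity of $s\mapsto\LL^s$,
$$
\int_Q\LL^{s^{i,N}(y)}f(y)\,G_N(dy)\to\int_Q\LL^{s^i(y)}f(y)\,G(dy).
$$
The same holds on terminal boxes. So \eqref{e:pair} passes to the limit. \qed

\subsection{The iteration}

Let $\PP_0$ consist of the single box $(0,1)^3\times\T^{d-3}$, labelled ${\sf T}(1,1/6)$. On this box the third coordinates of the two fields are $16$ and $84/5$. Put
$$
F(x,G):=\int\cos\big(2\pi(y_3-x_3)\big)\,G(dy),\qquad F_1:=\frac1{1+16(2\pi)^\alpha},\qquad F_2:=\frac1{1+\frac{84}5(2\pi)^\alpha}.
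$$
By \eqref{e:axis}, \eqref{e:pair} and Lemma \ref{l:wall}, every resolvent pair for the $i$-th field of $\PP_0$ has $F(x,G)=F_i$.

\begin{prop}\label{p:iter}
There are patterns $\PP_{k+1}=\PP_k^{N_k}$, $k\ge0$, with the following properties. Let $s^1_k,s^2_k$ be the fields of $\PP_k$, let $E_k$ be the union of its non-terminal boxes, and put $\eps_k:=2(5/6)^{\lceil k/2\rceil}$. Then $|E_k|<\eps_k$. Moreover, for $i=1,2$, every resolvent pair $(x,G)$ for $s^i_k$ satisfies
\begin{equation}\label{e:ind}
|F(x,G)-F_i|<\tfrac13|F_1-F_2|,\qquad G(E_n)<\eps_n\quad\text{for }0\le n\le k .
\end{equation}
\end{prop}
\pf The assertions hold for $k=0$. Suppose that they hold for $k$, and let $E^N$ be the union of the non-terminal boxes of $\PP_k^N$. The non-terminal boxes of $\PP_k$ all have type ${\sf T}$ if $k$ is even, and all have type ${\sf U}$ if $k$ is odd. Accordingly, $\vartheta_k:=\eps_{k+1}/\eps_k$ equals $5/6$ or $1$. By Lemma \ref{l:split}(c), $\limsup_N|E^N|\le\vartheta_k|E_k|<\eps_{k+1}$.

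Suppose that, for infinitely many $N$, some resolvent pair $(x_N,G_N)$ for a field of $\PP_k^N$ violates \eqref{e:ind} with $k+1$ in place of $k$ and $E_{k+1}=E^N$. Passing to a subsequence, we may assume that $i$ is fixed, that the same inequality is violated each time, and that $(x_N,G_N)\to(x,G)$. By Lemma \ref{l:hom}, $(x,G)$ is a resolvent pair for $s^i_k$, so it satisfies \eqref{e:ind}.

We have $F(x_N,G_N)\to F(x,G)$. For $n\le k$ the boundary of $E_n$ lies in finitely many walls, so $G_N(E_n)\to G(E_n)$. By \eqref{e:hom} and Lemma \ref{l:split}(c),
$$
\limsup_NG_N(E^N)\le\vartheta_kG(E_k)<\eps_{k+1}.
$$
Thus all the required inequalities hold for large $N$, a contradiction. So any sufficiently large $N$ can serve as $N_k$. \qed

This argument controls all resolvent pairs at once. It therefore needs no uniqueness theorem for the intermediate fields.

\section{Proofs of main results}

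\subsection{Existence and uniqueness in the plane}

Here and in the next subsection, $d=2$. For a finite measure $\nu$, let $\|\nu\|_1$ be its total mass. For $q>1$, let $\|\nu\|_q$ be the $L^q$ norm of its density, or $\infty$ if it has no density. The next lemma uses the familiar device of mollifying a measure together with its coefficients.

\begin{lemma}\label{l:dual}
Let $\lambda>0$, and let $G,\nu$ be non-zero finite measures such that $G(\lambda f-\LL^\mu f)=\nu(f)$ for all $f\in C_b^2$. If $r,s$ are as in Proposition \ref{p:Lp} and $r<\infty$, then $\|G\|_{r'}\le C_\lambda\|\nu\|_{s'}$.
\end{lemma}
\pf Let $G_\eps:=G*\eta_\eps>0$ and $\nu_\eps:=\nu*\eta_\eps$. By convexity, the kernel
$$
\hat\mu(x,\cdot):=\frac1{G_\eps(x)}\int\eta_\eps(x-y)\,\mu(y,\cdot)\,G(dy)
$$
is admissible. Each $D_\theta$ commutes with convolution. So, for $u\in C_c^\infty$,
$$
\int(\lambda u-\LL^{\hat\mu}u)\,G_\eps\,dx=G\big((\lambda-\LL^\mu)(u*\eta_\eps)\big)=\int u\,\nu_\eps\,dx .
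$$
Since $G_\eps,\nu_\eps\in L^2$, the equality of the two outer terms extends to all $u\in H^\alpha$. Take $u=R^{\hat\mu}_\lambda g$ with $g\in C_c^\infty$. Proposition \ref{p:Lp} gives $|\int gG_\eps\,dx|\le C_\lambda\|g\|_r\|\nu\|_{s'}$. Now let $\eps\to0$. \qed

\noindent{\bf Proof of Theorem \ref{t:main}.}
{\it Existence.} By Propositions \ref{p:L2} and \ref{p:holder}, the operators $\lambda R_\lambda$ extend from $L^2\cap C_0$ to positive contractions on $C_0$, and the resolvent identity holds. For $f\in C_c^2$ we have $\lambda R_\lambda f-f=R_\lambda\LL^\mu f$, whose supremum norm is at most $\|\LL^\mu f\|_\infty/\lambda$. Hence $\lambda R_\lambda\to I$ strongly on $C_0$ as $\lambda\to\infty$. By the Hille--Yosida theorem, $(R_\lambda)$ is the resolvent of a Feller semigroup $(P_t)$.

Let $U_\lambda(x,dy):=\int_0^\infty e^{-\lambda t}P_t(x,dy)\,dt$. Proposition \ref{p:Lp} shows that $U_\lambda(x,\cdot)$ has a density in $L^{p_0'}$. Approximating in $L^2\cap L^{p_0}$ by functions in $C_c$, we get
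\begin{equation}\label{e:UR}
U_\lambda g(x)=R_\lambda g(x)\qquad\text{for all }x\text{ and all bounded Borel }g\in L^2 .
\end{equation}
In particular $f=U_\lambda(\lambda f-\LL^\mu f)$ everywhere, for $f\in C_c^2$. It follows that
$$
e^{-\lambda t}P_tf=f-\int_0^te^{-\lambda s}P_s(\lambda f-\LL^\mu f)\,ds .
$$
Letting $\lambda\to0$ gives
\begin{equation}\label{e:forward}
P_tf=f+\int_0^tP_s\LL^\mu f\,ds,\qquad f\in C_c^2 .
\end{equation}
The choice $f=\zeta(\cdot/n)$ shows that $P_t1=1$. By \eqref{e:forward} and the Markov property, the Feller process solves the martingale problem for every initial law.

{\it Uniqueness.} Take any solution with initial law $\nu$, and let $\pi_t$ be the law of $X_t$. Fix $\lambda,\beta>0$. Let $\Gamma_j$ be the law of a sum of $j$ independent exponential variables of rate $\beta$, with $\Gamma_0=\delta_0$. Put
$$
\nu_j:=\int\pi_s\,\Gamma_j(ds),\qquad G:=\int\!\!\int_0^\infty e^{-\lambda t}\pi_{s+t}\,dt\,\Gamma_{k_0}(ds).
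$$
By \eqref{e:dynkin}, for $f\in C_b^2$ and $j\ge1$,
\begin{equation}\label{e:chain}
\nu_j(\beta f-\LL^\mu f)=\beta\nu_{j-1}(f),\qquad G(\lambda f-\LL^\mu f)=\nu_{k_0}(f).
\end{equation}

Put $r_j:=2k_0/j$, so that $r_0=\infty$ and $r_{k_0}=2$. Lemma \ref{l:dual} gives
$$
\|\nu_j\|_{r_j'}\le C_\beta\|\nu_{j-1}\|_{r_{j-1}'},\qquad1\le j\le k_0 .
$$
Since $\|\nu_0\|_1=1$, we get $\nu_{k_0}\in L^2$. Lemma \ref{l:dual} with $r=s=2$ then gives $G\in L^2$. So the second identity in \eqref{e:chain} extends from $C_c^\infty$ to $H^\alpha$. Taking $f=R_\lambda g$ with $g\in C_c^\infty$, we obtain $G(g)=\nu_{k_0}(R_\lambda g)$.

Now let $\beta\to\infty$. The paths are right continuous, and $R_\lambda g$ is bounded and continuous. Therefore
$$
\int_0^\infty e^{-\lambda t}\pi_t(g)\,dt=\nu(R_\lambda g).
$$
By uniqueness of Laplace transforms and right continuity, $\nu$ determines every $\pi_t$. Now (M1) proves (i). Part (ii) follows from \eqref{e:UR} and Proposition \ref{p:L2}(a). \qed

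\subsection{Properties of the semigroup $(P_t^\mu)_{t\ge0}$}

\noindent{\bf Proof of Theorem \ref{t:kernel}.}
Write $P_t=P_t^\mu$, and let $A$ be its generator on the space of complex-valued functions in $C_0$. Proposition \ref{p:holder} extends by density to $f\in C_0$. Hence
\begin{equation}\label{e:domain}
[u]_\gamma\le C(\|u\|_\infty+\|Au\|_\infty),\qquad u\in D(A).
\end{equation}

(1) We claim that
\begin{equation}\label{e:sector}
|z|\,\|u\|_\infty\le C\|zu-Au\|_\infty,\qquad u\in D(A),\ {\rm Re}\,z>0 .
\end{equation}
By \eqref{e:scale} we may take $|z|=1$. We may also assume that $\|u\|_\infty=u(x_0)=1$ for some $x_0$, and that $\eps:=\|zu-Au\|_\infty\le1$. From
$$
e^{-z}P_1u=u-\int_0^1e^{-zs}P_s(zu-Au)\,ds
$$
we get
\begin{equation}\label{e:eps}
\E_{x_0}\big[1-{\rm Re}\,(e^{-z}u(X_1))\big]\le\eps .
\end{equation}
The expression in brackets is non-negative. There is an absolute constant $c_0>0$ such that $1-{\rm Re}\,e^{-z}\ge2c_0$ for all $z$ under consideration. Since $\|Au\|_\infty\le2$, \eqref{e:domain} gives a radius $r=r(\alpha,\kappa_0,\kappa_1)$ such that $|u-1|\le c_0$ on $x_0+B_r$. So \eqref{e:eps} implies that
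$$
\eps\ge c_0\,\P_{x_0}(|X_1-x_0|<r).
$$

Let $\phi_r(y):=\phi(3(y-x_0)/r)$, with $\phi$ from Lemma \ref{l:barrier}. Then $\LL^\mu\phi_r\ge-C\phi_r$, so \eqref{e:forward} gives $P_1\phi_r(x_0)\ge e^{-C}\phi(0)$. Since $\phi_r$ is bounded and vanishes outside $x_0+B_r$, the last probability is at least $c$. Thus $\eps\ge c$, which proves \eqref{e:sector}.

A contraction semigroup satisfying \eqref{e:sector} is bounded analytic \cite[Theorem II.4.6]{EN}. The Cauchy integral formula then gives $\|A^jP_t\|\le C_jt^{-j}$, with constants depending only on $j$ and on the constant in \eqref{e:sector}.

(2) and (3) Applying Proposition \ref{p:Lp} $k_0$ times gives $\|R_1^{k_0}f\|_\infty\le C\|f\|_2$. For $f\in C_c$ and $j=0,1$ we have
$$
A^jP_1f=A^j(1-A)^{k_0}P_1R_1^{k_0}f .
$$
Together with (1) and \eqref{e:domain}, this shows that
$$
\|P_1f\|_\infty+\|AP_1f\|_\infty+[P_1f]_\gamma\le C\min(\|f\|_2,\|f\|_\infty).
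$$
By scaling, for all $t>0$,
$$
\|P_tf\|_\infty+t\|AP_tf\|_\infty+t^{\gamma/\alpha}[P_tf]_\gamma\le C\min(t^{-1/\alpha}\|f\|_2,\|f\|_\infty).
$$
Also $\|P_{t'}f-P_tf\|_\infty\le(t'-t)\|AP_tf\|_\infty$ for $t'\ge t$. By duality, the density exists and both estimates hold for $q=1$ and $q=2$. H\"older's inequality gives the remaining values of $q$.

(4) Let $f\in C_c$. By Propositions \ref{p:L2}(b) and \ref{p:holder}, $R_1^{\mu_n}f\to R_1^\mu f$ in $L^2$ with bounded H\"older seminorms. So the convergence is uniform. It extends to $f\in C_0$ by density. The Trotter--Kato theorem \cite[Theorem III.4.8]{EN} gives the claim. \qed

\subsection{Non-uniqueness in higher dimensions}

We return to the setting of Section 4. Functions on $\T^d$ are identified with periodic functions on $\R^d$.

\begin{lemma}\label{l:limit}
Let $s$ and $s_n$ be fields, and let $\P_n$ solve the martingale problem for $s_n$ from a fixed point $x$. Suppose that there are continuous functions $\chi_m:\T^d\to[0,1]$ such that

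\noindent (a) for each $m$, $\chi_ms$ is continuous and $\chi_ms_n\to\chi_ms$ uniformly as $n\to\infty$;

\noindent (b) $\lim_{m}\limsup_nG_{\P_n}(1-\chi_m)=0$.

\noindent Then a subsequence of $(\P_n)$ converges to a solution $\P$ for $s$ from $x$. Along it $G_{\P_n}\to G_\P$, and $\lim_mG_\P(1-\chi_m)=0$.
\end{lemma}
\pf By (M3) we may assume that $\P_n\to\P$. For bounded continuous $h$, the map $X\mapsto\int_0^\infty e^{-t}h(X_t)\,dt$ is continuous on path space. This gives the assertions about $G_\P$.

Let $f\in C_b^2$. By (a), the functions $\chi_m(y)\LL^{s_n(y)}f(y)$ converge uniformly to the bounded continuous function $\chi_m(y)\LL^{s(y)}f(y)$. In the martingale identity up to time $t$, multiplying the generator by $\chi_m$ causes an error of at most $C_fe^tG_{\P_n}(1-\chi_m)$. The corresponding bound holds under $\P$. Let $n\to\infty$ and then $m\to\infty$. We obtain the martingale identity under $\P$ at all times that are not fixed discontinuities. Right continuity gives it at all times. \qed

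\noindent{\bf Proof of Theorem \ref{t:counter}.}
Take the patterns of Proposition \ref{p:iter}. Terminal boxes are never changed. Let $O$ be the union of the terminal boxes of all the $\PP_k$. It is open. For every $k$, its complement lies in the union of $E_k$ and finitely many walls, so $O$ has full measure.

On a terminal box the two fields equal the same vertex of $\Sigma$. Let $s$ take this value there, and put $s=(22,1,1)$ outside $O$. Put $\sigma:=\sigma^{(r)}$ wherever $s$ is the vertex with $s_r=22$. Then (1) holds, and the generator of \eqref{e:sde} is the operator defined by the field $s$.

Fix $x\in\R^d$ and $i\in\{1,2\}$. We first obtain a solution $\P^i_k$ from $x$ for each field $s^i_k$. Mollify $s^i_k$ with compactly supported mollifiers. The resulting fields are continuous, so they have solutions by (M2). They converge to $s^i_k$ locally uniformly on the boxes of $\PP_k$. Apply Lemma \ref{l:limit}, with functions $\chi_m$ that vanish near the walls of $\PP_k$ and equal $1$ outside shrinking neighborhoods of those walls. Condition (b) follows from Lemma \ref{l:wall}.

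Next we let $k\to\infty$. Choose $\chi_m$ supported in the terminal boxes of $\PP_m$, and equal to $1$ on them except in a neighborhood of the walls of $\PP_m$. By Lemma \ref{l:wall}, this neighborhood can be taken so small that every resolvent pair gives it mass at most $1/m$. For $k\ge m$ we have $\chi_ms^i_k=\chi_ms$, and \eqref{e:ind} gives
$$
G_{\P^i_k}(1-\chi_m)\le\eps_m+1/m .
$$
Lemma \ref{l:limit} now yields a solution $\P^i$ for $s$ from $x$. Since every $\chi_m$ vanishes outside $O$, we have $G_{\P^i}(O)=1$. By \eqref{e:ind},
$$
|F(x,G_{\P^i})-F_i|\le\tfrac13|F_1-F_2|,\qquad i=1,2 .
$$
As $F_1\ne F_2$, it follows that $\P^1\ne\P^2$. By (M4), these are the laws of two weak solutions of \eqref{e:sde}. \qed

\noindent{\bf Proof of Corollary \ref{c:sde}.}
For $d=2$, use Theorem \ref{t:main} and (M4). For $d\ge3$, use Theorem \ref{t:counter}. For $d=1$, adjoin an independent symmetric $\alpha$-stable process as a second coordinate. This turns any solution into a solution of a planar equation with coefficient ${\rm diag}(\sigma(x_1),1)$. Conversely, the first coordinate of a solution of that planar equation solves the original one. So the case $d=1$ follows from the case $d=2$. \qed

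\begin{thebibliography}{99}
\small

\bibitem{AFS} K. Astala, D. Faraco and L. Sz\'ekelyhidi Jr., Convex integration and the $L^p$ theory of elliptic equations. {\it Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} {\bf 7} (2008), 1--50.

\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, {\it Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}. Princeton University Press, 2009.

\bibitem{BC} R. F. Bass and Z.-Q. Chen, Systems of equations driven by stable processes. {\it Probab. Theory Related Fields} {\bf 134} (2006), 175--214.

\bibitem{BT} R. F. Bass and H. Tang, The martingale problem for a class of stable-like processes. {\it Stochastic Process. Appl.} {\bf 119} (2009), 1144--1167.

\bibitem{CC} L. A. Caffarelli and X. Cabr\'e, {\it Fully Nonlinear Elliptic Equations}. American Mathematical Society, 1995.

\bibitem{CS} L. Caffarelli and L. Silvestre, Regularity theory for fully nonlinear integro-differential equations. {\it Comm. Pure Appl. Math.} {\bf 62} (2009), 597--638.

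\bibitem{CZ} Z.-Q. Chen and X. Zhang, Heat kernels and analyticity of non-symmetric jump diffusion semigroups. {\it Probab. Theory Related Fields} {\bf 165} (2016), 267--312.

\bibitem{DJK} H. Dong, P. Jung and D. Kim, Boundedness and $L_p$-estimates for non-local operators with square-Dini continuous coefficients. arXiv:2611.31039.

\bibitem{EN} K.-J. Engel and R. Nagel, {\it One-Parameter Semigroups for Linear Evolution Equations}. Springer, 2000.

\bibitem{EK} S. N. Ethier and T. G. Kurtz, {\it Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{JX} Y. Jiang and L. Xu, A counterexample to integral Aleksandrov--Bakelman--Pucci estimates for a nonlocal operator. arXiv:2610.16162.

\bibitem{KSV} P. Kim, R. Song and Z. Vondra\v{c}ek, Heat kernels of non-symmetric jump processes: beyond the stable case. {\it Potential Anal.} {\bf 49} (2018), 37--90.

\bibitem{Ko} T. Komatsu, On the martingale problem for generators of stable processes with perturbations. {\it Osaka J. Math.} {\bf 21} (1984), 113--132.

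\bibitem{Kr} N. V. Krylov, On It\^o's stochastic integral equations. {\it Theory Probab. Appl.} {\bf 14} (1969), 330--336.

\bibitem{Kuhn} F. K\"uhn, Existence of (Markovian) solutions to martingale problems associated with L\'evy-type operators. {\it Electron. J. Probab.} {\bf 25} (2020), no. 16.

\bibitem{Ku} T. G. Kurtz, Equivalence of stochastic equations and martingale problems. In {\it Stochastic Analysis 2010}, Springer, 2011, 113--130.

\bibitem{MP} R. Mikulevi\v{c}ius and H. Pragarauskas, On the martingale problem associated with nondegenerate L\'evy operators. {\it Lithuanian Math. J.} {\bf 32} (1992), 297--311.

\bibitem{Na} N. Nadirashvili, Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators. {\it Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} {\bf 24} (1997), 537--549.

\bibitem{Ry} J. Ryu, Sobolev regularity for nondivergence form nonlocal equations with irregular kernels. arXiv:2611.20875.

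\bibitem{Sa} M. V. Safonov, Nonuniqueness for second-order elliptic equations with measurable coefficients. {\it SIAM J. Math. Anal.} {\bf 30} (1999), 879--895.

\bibitem{Sch} I. J. Schoenberg, Metric spaces and positive definite functions. {\it Trans. Amer. Math. Soc.} {\bf 44} (1938), 522--536.

\bibitem{Za} P. A. Zanzotto, On stochastic differential equations driven by a Cauchy process and other stable L\'evy motions. {\it Ann. Probab.} {\bf 30} (2002), 802--825.

\end{thebibliography}

\end{document}
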